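\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inter}{int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\title{Steady Gradient Ricci Solitons with Prescribed Asymptotic Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $p,q\geq2$ we construct a two-parameter family of $O(p)\times O(q)$ symmetric steady gradient Ricci solitons with positive curvature operator, asymptotic to planar sectors of every acute angle. For $p,q\geq 3$ they are non-collapsed, yet their curvature does not decay. We also determine exactly which full-dimensional convex cones in $\R^{n-1}$ are asymptotic cones of $n$-dimensional steady solitons with positive curvature operator. In every dimension $n\geq4$ this gives infinite-dimensional families, and examples whose potential has no critical point.
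\end{abstract}

\maketitle

\section{Introduction}

A steady gradient Ricci soliton is a complete Riemannian manifold $(M^n,g)$ with a function $f$ such that
\[
\Ric(g)=\nabla^2f .
\]
Pulling $g$ back by the flow of $-\nabla f$ gives an eternal Ricci flow, and such flows serve as models of Type II singularities. We write $R$ for the scalar curvature and always normalise the constant $R+|\nabla f|^2$ to be $1$. A critical point of $f$ is called a \emph{vertex}.

The classical positively curved examples are the rotationally symmetric cigar and Bryant solitons. Lai \cite{Lai24} obtained the $O(1)\times O(n-1)$ symmetric flying wings as limits of expanding solitons, and showed that in dimension three every sector of angle less than $\pi$ is an asymptotic cone \cite{LaiCones}. For K\"ahler examples see \cite{CCL}. Chan, Lai and Lee \cite{CLL} constructed an $(n-2)$-parameter family with $\Rm\geq0$ and prescribed Ricci eigenvalues at a vertex. Non-collapsed solitons with $\Rm>0$ have recently been classified in dimension four \cite{Deng,Fang}. Their curvature decays and their asymptotic cone is a ray; see also \cite{HHS}, and \cite{Xiao} for $O(n-1)$ symmetric solitons in higher dimensions.

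Our starting point is the work of Lavoyer and Peachey \cite{LP} on $O(p)\times O(q)$ symmetry in dimension $p+q$. Let $\Sigma_p\cong\R^p$ and $\Sigma_q\cong\R^q$ be the fixed sets of $O(q)$ and $O(p)$, and let $\lambda_p,\lambda_q$ be their sectional curvatures at the vertex. For each $\theta\in(0,1)$, Theorem 1.1 of \cite{LP} provides a soliton with $\lambda_p=\theta\lambda_q$, whose ideal boundary is left undetermined. We find a second parameter, and prescribe the geometry at infinity.

\begin{thm}\label{thmA}
Let $p,q\geq2$, and let $\alpha,\beta>0$ with $\alpha+\beta<\pi/2$. There is an $O(p)\times O(q)$ symmetric steady gradient Ricci soliton of dimension $p+q$ with positive curvature operator such that:
\begin{enumerate}[(i)]
\item its asymptotic cone is a planar sector of angle $\alpha+\beta$;
\item $f$ blows down to $x\mapsto e\cdot x$, where the unit vector $e$ makes angles $\alpha$ and $\beta$ with the blow-downs of $\Sigma_q$ and $\Sigma_p$;
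\item $R\geq\sin^2\alpha$ on $\Sigma_q$ and $R\geq\sin^2\beta$ on $\Sigma_p$;
\item if $p,q\geq3$, it is $\kappa$-non-collapsed on all scales.
\end{enumerate}
\end{thm}

The range of angles is optimal (Remark \ref{rmkrange}). By (iii) and (iv), the curvature decay seen in dimension four fails in every dimension $n\geq6$. The next statement shows that each ratio $\theta$ is attained by a continuum of solitons with different asymptotic cones.

\begin{thm}\label{thmB}
Let $\theta>0$ and $L\in(0,\pi/2)$ satisfy
\[
\cot^2L<\frac{p(p-1)}{q(q-1)}\,\theta<\tan^2L .
\]
Then there is a soliton as in Theorem \ref{thmA} with $\alpha+\beta=L$ and $\lambda_p=\theta\lambda_q$.
\end{thm}

The asymptotic cone of a steady soliton with $\Rm>0$ has dimension at most $n-1$. Among Euclidean cones of this dimension we obtain a complete answer. Call a cone $K\subset\R^k$ \emph{circumscribed} if there are a unit vector $e$, a number $c\in(0,1)$ and a non-empty set $\mathcal A$ of unit vectors such that
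\[
K=\bigcap_{\nu\in\mathcal A}\{\nu\cdot x\geq0\},\qquad \nu\cdot e=c\quad\text{for all }\nu\in\mathcal A .
\]
Thus all faces of $K$ are tangent to one round cone.

\begin{thm}\label{thmC}
Let $n\geq3$ and let $K\subset\R^{n-1}$ be a closed convex cone with non-empty interior. Then $K$ is isometric to the asymptotic cone of an $n$-dimensional steady gradient Ricci soliton with positive curvature operator if and only if $K$ is circumscribed and contains no line. In that case the soliton can be chosen to have an effective isometric $O(2)$ action, and so that $f$ blows down to $x\mapsto e\cdot x$.
\end{thm}

No symmetry is assumed in the ``only if'' part. For $n=3$ the ``if'' part recovers the sectors of \cite{LaiCones}. For $n\geq4$ the set $\mathcal A$ can be any closed subset of an $(n-3)$-sphere that spans $\R^{n-1}$, and different sets give different cones. So the family is infinite-dimensional. It contains, for instance, every simplicial cone.

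A steady soliton with $\Rm>0$ has a vertex if $n=3$ \cite{LaiO2}, or if $n=4$ and it is non-collapsed \cite{Deng,Fang}. This is false in general.

\begin{cor}\label{corD}
For every $n\geq4$ there is an $n$-dimensional steady gradient Ricci soliton with positive curvature operator on which $f$ has no critical point and $R$ does not attain its supremum.
\end{cor}

\begin{rmk}
We do not prove that every $(n-1)$-dimensional asymptotic cone is Euclidean, and we prove no uniqueness statement. Theorem 1.2 of \cite{LP} assumes that the ideal boundary is a $p$-disk. By Theorem \ref{thmA} this does not follow from symmetry and positive curvature, but we do not decide whether it holds for the particular solitons of \cite{LP}.
\end{rmk}

\textbf{Outline.} Section \ref{s2} collects background. We do not use expanding solitons. Instead, in Section \ref{s3} we write down a metric with $\Rm\geq0$ and asymptotic cone $K$, together with a map $X$ to $\R^k$. In Section \ref{s4} we evolve the metric by Ricci flow and $X$ by the heat equation. We show that each face moves at the speed of a model soliton, and deduce from the linear trace Harnack inequality that every long-time limit is a steady soliton. In Section \ref{s5} we identify its cone, and prove the converse in Theorem \ref{thmC} by a Gauss--Bonnet argument.

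Several ideas have precedents. Circumscribed bodies, and the use of the Harnack inequality to recognise translators, appear for mean curvature flow in the work of Bourni, Langford and Tinaglia \cite{BLT}. The heat flow of convex functions along Ricci flow is due to Ni \cite{Ni}. Barriers made of sums of exponentials are familiar from travelling fronts \cite{HN}, and Lemma \ref{lemgrad} is a gradient estimate in the spirit of Modica \cite{Mod}.

\section{Preliminaries}\label{s2}

All Ricci flows below are complete, with $\Rm\geq0$ and bounded curvature on compact time intervals. Put $\Box=\partial_t-\Delta$. For symmetric $2$-tensors, $|S|\leq T$ means $-T\leq S\leq T$, and $S=O(T)$ means $|S|\leq CT$.

If $\Box\xi=0$, then $\nabla^2\xi$ solves the Lichnerowicz heat equation, as does $\Ric$. Bounded solutions of this equation stay non-negative if they are so initially \cite{Ni}. If also $\Box\eta=0$, then
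\begin{equation}\label{evol}
\Box R=2|\Ric|^2,\qquad \Box\Delta\xi=2\langle\Ric,\nabla^2\xi\rangle,\qquad \Box\langle\nabla\xi,\nabla\eta\rangle=-2\langle\nabla^2\xi,\nabla^2\eta\rangle .
\end{equation}
We use Hamilton's strong maximum principle \cite{Ham86} in two forms. If $\Ric$ has a null vector on an ancient flow, then at some earlier time its kernel is non-trivial and parallel. On a steady soliton, the kernel of $\Ric$ and the image of $\Rm$ are parallel, and the latter is the holonomy algebra.

\begin{thm}[Chow--Hamilton \cite{CH}; see also \cite{CL}]\label{harnack}
Let $h>0$ solve the Lichnerowicz heat equation on $M\times[0,T]$, with $h$ and its derivatives bounded. Set $V=-h^{-1}\dv h$ and $\mathcal Z=\dv\dv h+\langle\Ric,h\rangle+\langle\dv h,V\rangle$. Then $\mathcal Z+\tr h/(2t)\geq0$, and
\begin{equation}\label{harnackevol}
\Box\mathcal Z=2\langle h,\mathcal M(V)\rangle+2\sum_i h\big(\nabla_{e_i}V-\Ric(e_i),\nabla_{e_i}V-\Ric(e_i)\big).
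\end{equation}
Here $\mathcal M(V)$ is Hamilton's matrix Harnack expression without its $1/t$ term, which is non-negative on ancient flows \cite{Ham93}.
\end{thm}

\begin{lem}\label{lemmin}
Let $\Box\xi=0$ and $h=\nabla^2\xi>0$. Suppose $\xi(\cdot,t)$ attains its minimum $m(t)$ at $y(t)$. Then $m'=\Delta\xi$ and $m''=\mathcal Z$ at $y(t)$.
\end{lem}
\begin{proof}
The first formula is clear. We have $\dv h=\nabla\Delta\xi+\Ric(\nabla\xi)$, so differentiating $\nabla\xi(y(t),t)=0$ gives $y'=V$. At $y(t)$ we also have $\dv\dv h=\Delta\Delta\xi+\langle\Ric,h\rangle$. By \eqref{evol}, $\mathcal Z=\partial_t\Delta\xi+\langle\nabla\Delta\xi,y'\rangle=m''$.
\end{proof}

\subsection{Metric geometry}
If $\Ric\geq0$ and $\gamma:[0,l]\to M$ is minimising and of unit speed, the second variation formula gives
\begin{equation}\label{secondvar}
\int_s^{l-s}\Ric(\gamma',\gamma')\leq\frac{2(n-1)}{s},\qquad 0<s\leq l/2 .
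\end{equation}
We also use the following results.
\begin{itemize}
\item A complete metric on $\R^n$ with $0\leq\sec\leq1$ has injectivity radius at least $\pi$ \cite{Sha}.
\item A non-flat ancient flow with bounded $\Rm\geq0$ has zero asymptotic volume ratio \cite[11.4]{Per}. Hence its asymptotic cone has dimension less than $n$.
\item A complete manifold with $\sec\geq0$ satisfies $\int_{B(x,r)}R\leq C(n)r^{n-2}$ \cite{Pet}.
\end{itemize}

\subsection{Rotationally symmetric models}
For $q=d+1\geq2$ and $c>0$, let $N^q_c=(\R^q,d\rho^2+u(\rho)^2g_{\Sp^d})$ be the cigar or Bryant soliton, scaled so that $R=c^2$ at the tip. Write its potential as $cZ$, with $Z(0)=0$, and put
\[
A=\nabla^2Z=c^{-1}\Ric>0,\qquad Q=1-|\nabla Z|^2\in(0,1].
\]
Then $\Delta Z=cQ$, and $\Box Z=-c$ along the soliton flow. On the cigar,
\[
u=\tfrac2c\tanh\tfrac{c\rho}2,\qquad Q=e^{-cZ}=1-\tfrac{c^2}{4}u^2 .
\]
On the Bryant soliton, $u\asymp\rho^{1/2}$, $u'\asymp\rho^{-1/2}$, $u''=O(\rho^{-3/2})$ and $R=O(\rho^{-1})$ as $\rho\to\infty$ \cite[Chapter 1]{Book}. We regard $Z$ and $\varphi=u'/u$ as functions of $\omega=\log u$, and denote $\omega$-derivatives by dots.

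\section{The initial metrics}\label{s3}

We treat two settings at once.

\smallskip
\textbf{(S)} Here $k=2$, and $K$ is a sector of angle $L=\alpha+\beta<\pi/2$ with inner unit normals $\nu_1,\nu_2$. Let $e\in K$ be the unit vector with $c_1:=\nu_1\cdot e=\sin\alpha$ and $c_2:=\nu_2\cdot e=\sin\beta$. For $j\in\{1,2\}$ put $\Psi_j(x)=\nu_j\cdot x$, and let $(q_1,q_2)=(p,q)$.

\textbf{(C)} Here $k=n-1$, and $K$ is circumscribed and contains no line. Choose an at most countable dense set $\{\nu_i\}\subset\mathcal A$ and weights $\mu_i>0$ with sum $1$. There is a single index $j=1$, with $q_1=2$, $c_1=c$ and
\[
\Psi_1(x)=\Psi(x)=-b^{-1}\log\sum_i\mu_ie^{-b\,\nu_i\cdot x},\qquad b=c/5 .
\]

In (C), $\nabla\Psi$ is a weighted mean of the $\nu_i$, and $-\nabla^2\Psi$ is $b$ times their covariance. Thus in both settings $\Psi_j$ is concave, $|\nabla\Psi_j|\leq1$, $\partial_e\Psi_j=c_j$, and $\partial_v\Psi_j\geq0$ for $v\in K$. The set $\Omega=\bigcap_j\{\Psi_j\geq0\}$ contains $K$, and each $\nu_i\cdot x$ is bounded below on $\Omega$.

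Let $N_j=N^{q_j}_{c_j}$ and $H=\prod_jO(q_j)$. Define
\[
M=\Big\{(x,y)\in\R^k\times\prod_jN_j:\ Z_j(y_j)=\Psi_j(x)\text{ for all }j\Big\},\qquad g_0=dx^2+\sum_j\big(g_{N_j}-dZ_j^2\big).
\]
Let $X:M\to\Omega$ be the projection, and write $X_a=a\cdot X$ for $a\in\R^k$. The group $H$ acts isometrically, with principal orbits of codimension $k$.

We have $g_0\geq dx^2$ and $g_0\geq g_{N_j}$. Moreover, $M$ is a graph with bounded derivatives over $N_1\times N_2$ in (S), and over $e^\perp\times N_1$ in (C). So $M\cong\R^n$ is bi-Lipschitz to this product, and $\Rm(g_0)$, $dX$ and all their covariant derivatives are bounded.

From now on constants depend only on the data. In (S) they are uniform when $L$ is fixed and $\alpha$ lies in a compact subset of $(0,L)$.

\begin{prop}\label{propinit}
The metric $g_0$ has $\Rm\geq0$ and $\Ric>0$, and the following hold.
\begin{enumerate}[(P1)]
\item $|\nabla X_a|\leq|a|$ for all $a$, $\nabla^2X_v\geq0$ for $v\in K$, and $C^{-1}\Ric\leq\nabla^2X_e\leq C\Ric$.
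\item $|dX(\nabla X_v)-v|\leq C\Delta X_v$ for $v\in K$.
\item For each normal $\nu=\nu_i$ there is $v\in K$ with $\nu\cdot v=0$ and the following property. For every $\ep\in(0,1]$ there is $\Lambda\geq1$ such that $\bar v=\ep e+\Lambda v$ satisfies
\[
|\Ric-\nabla^2X_e|\leq\nabla^2X_{\bar v},\qquad|\Delta X+dX(\nabla X_e)-e|\leq C\Delta X_{\bar v}.
\]
The constant $C$ is independent of $\ep$ and $i$. In (S), $\Lambda$ is independent of $\ep$.
\end{enumerate}
\end{prop}

\begin{proof}
Add one coordinate $z_j$ for each $j$, and use the ambient metric $dx^2+\sum_j(g_{N_j}-dz_j^2)$. Then $(M,g_0)$ is the common zero set of the functions $Z_j-z_j$ and $z_j-\Psi_j$. Their ambient Hessians are $A_j\geq0$ and $S_j:=-\nabla^2\Psi_j\geq0$. Put $Q=\operatorname{diag}(Q_j)$ and $E_{ij}=\delta_{ij}-\nabla\Psi_i\cdot\nabla\Psi_j$. The Gram matrix of their gradients has inverse
\begin{equation}\label{gram}
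\begin{pmatrix}-Q&I\\ I&-E\end{pmatrix}^{-1}=\begin{pmatrix}E(I-QE)^{-1}&(I-EQ)^{-1}\\ (I-QE)^{-1}&Q(I-EQ)^{-1}\end{pmatrix}.
\end{equation}
In (C), $0\leq E\leq1-c^2$. In (S), $E$ has zero diagonal and off-diagonal entries $\cos L$. By the Neumann series, all entries of \eqref{gram} are non-negative and bounded.

Let $\wedge$ be the Kulkarni--Nomizu product, normalised so that $h\wedge h$ is the curvature of a Euclidean hypersurface with second fundamental form $h$. By the Gauss equation, $\Rm(g_0)$ is the restriction of $\sum_j\Rm_{N_j}$ plus the products $h\wedge h'$, for $h,h'\in\{A_j,S_j\}$, with coefficients \eqref{gram}. Products of non-negative forms are non-negative curvature operators, so $\Rm(g_0)\geq0$. In the same way,
\begin{align}
\nabla^2X_a&=\sum_i(\partial_a\Psi_i)\,T_i,\qquad T_i:=\sum_j\big[(I-QE)^{-1}\big]_{ij}(A_j+Q_jS_j),\label{hess}\\
dX(\nabla X_a)&=a-\sum_{i,j}\partial_a\Psi_i\,Q_i\big[(I-EQ)^{-1}\big]_{ij}\nabla\Psi_j .\label{dXdX}
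\end{align}

We now take traces with respect to $g_0$. The dual metric of $g_0$ projects to $g_{N_j}^{-1}-\delta_j\,\partial_\rho\otimes\partial_\rho$ on $N_j$, where $\delta_j=(1-Q_j)[E(I-QE)^{-1}]_{jj}$. So $\delta_1\leq E$ in (C), while $\delta_1\leq Q_2\cos^2L$ and $\delta_2\leq Q_1\cos^2L$ in (S). It follows that
\begin{equation}\label{traces}
(1-\delta_j)c_jQ_j\leq\tr A_j\leq c_jQ_j ,
\end{equation}
and that the contribution of $\Rm_{N_j}$ to $\Ric$ lies between $(1-\delta_j)c_jA_j$ and $c_jA_j$. In (C), $\tr S_1\leq bE$. The contribution of $2h\wedge h'$ to $\Ric$ is $(\tr h)h'+(\tr h')h-hh'-h'h$, and
\begin{equation}\label{cross}
|(hh'+h'h)(Y,Y)|\leq2\sqrt{\tr h\,\tr h'\,h(Y,Y)\,h'(Y,Y)} .
\end{equation}

Let $T=\sum_j(A_j+Q_jS_j)$. The estimates above give $\nabla^2X_e\asymp T$ and $C^{-1}\sum_jA_j\leq\Ric\leq CT$. In (C) we have $A_1\geq\frac c2Q_1\vartheta^2$, where $\vartheta$ is the unit covector along the circle orbits. Hence the term $A_1\wedge S_1$ gives $\Ric\geq\frac c2Q_1S_1$. So $\Ric\asymp T$ in both settings, which proves (P1). In (C), a null vector of $T$ has the form $(\xi,0)$, with $\nu_i\cdot\xi$ independent of $i$ and equal to $\nabla\Psi\cdot\xi=0$. The $\nu_i$ span $\R^k$, so $\xi=0$. Thus $\Ric>0$.

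For $v\in K$, \eqref{hess} and \eqref{traces} give $\Delta X_v\geq C^{-1}\sum_iQ_i\partial_v\Psi_i$. With \eqref{dXdX} this proves (P2). We also obtain
\begin{equation}\label{defect}
\Delta X+dX(\nabla X_e)-e=\sum_{i,j}\big[(I-QE)^{-1}\big]_{ij}\big(\tr A_j-c_jQ_j+Q_j\tr S_j\big)\nabla\Psi_i .
\end{equation}

For (P3) in (C), take $v=e-c\nu\in K$. Then $\partial_v\Psi=c(1-\nu\cdot\nabla\Psi)\geq cE/2$, so $\nabla^2X_v\geq\frac c2ET$. The right side of \eqref{defect} is $O(EQ_1)=O(\Delta X_v)$. By \eqref{traces} and \eqref{cross}, both $\Ric$ and $\nabla^2X_e$ equal $cT+O(\sqrt E\,T)$. Since $C\sqrt E\leq c\ep+\frac c2\Lambda E$ for large $\Lambda$, (P3) follows.

In (S), say $\nu=\nu_2$, and let $v\in K$ be the unit vector orthogonal to $\nu_2$. Then $\nabla^2X_v$ is a positive multiple of $T_1\geq A_1+Q_1\cos L\,A_2$. By the bounds above, $\Ric-c_2A_2=O(A_1+Q_1A_2)$; here we use that the coefficient of $A_2\wedge A_2$ is $O(Q_1)$. Since $T_2=A_2+Q_2\cos L\,T_1$, we also have $\nabla^2X_e-c_2A_2=O(T_1)$. Finally, \eqref{defect} is $O(Q_1Q_2)=O(\Delta X_v)$. This proves (P3).
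\end{proof}

\section{Constructing the steady solitons}\label{s4}

Let $g(t)$ be the Ricci flow of bounded curvature starting at $g_0$. Extend $X$ by $\Box X=0$, with $X(\cdot,t)-X(\cdot,0)$ bounded on compact time intervals. By uniqueness \cite{CZ}, both are $H$-invariant.

\begin{lem}\label{lempres}
The flow exists for all $t\geq0$, with $\Rm\geq0$, $\Ric>0$ and uniformly bounded curvature. Properties (P1)--(P3) hold at all times, with constants independent of $t$. Moreover,
\begin{equation}\label{Xbounds}
|\nabla^2X_a|\leq C|a|\Ric,\qquad |dX\circ dX^*-I|\leq CR .
\end{equation}
\end{lem}
\begin{proof}
The bound on $|\nabla X_a|$ persists by \eqref{evol}. The tensor inequalities in (P1) and (P3) persist because they compare solutions of the Lichnerowicz heat equation. Since $e\in\inter K$, we have $C|a|e\pm a\in K$, which gives the first bound in \eqref{Xbounds}. As $0\leq\Ric\leq C\nabla^2X_e$, the function $R+C^2|\nabla X_e|^2$ is a subsolution. So the curvature is uniformly bounded and the flow is immortal.

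If $|h|\leq h'$ and $|S|\leq S'$, then $|\langle h,S\rangle|\leq\langle h',S'\rangle$. Hence \eqref{evol} gives, for unit $a$,
\[
|\Box\langle\nabla X_a,\nabla X_v\rangle|\leq C\,\Box\Delta X_v,\qquad\big|\Box\big(\Delta X_a+\langle\nabla X_a,\nabla X_e\rangle\big)\big|\leq C\,\Box\Delta X_{\bar v}.
\]
The maximum principle now preserves the remaining inequalities in (P2) and (P3). The second bound in \eqref{Xbounds} follows from (P2), since $K$ spans $\R^k$.
\end{proof}

In particular the injectivity radius is uniformly bounded below, and $|\partial_tX|\leq C$. Let $u_j$ be the radius of the $O(q_j)$ orbits, and call $\{u_j=0\}$ the $j$-th \emph{axis}. Since $u_j$ is non-increasing in $t$, the model functions $\varphi_j$ and $Z_j$ can be evaluated at $\log u_j$. We regard them as functions on $M\times[0,\infty)$, and omit $j$ when it is fixed.

\begin{lem}\label{lemgrad}
We have $|\nabla\log u|\leq\varphi$ at all times. Consequently:
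\begin{enumerate}[(a)]
\item $|\nabla u^2|\leq C$;
\item on the axis, the sectional curvature $\lambda$ of the normal space satisfies $R\geq q_j(q_j-1)\lambda\geq c_j^2$;
\item $\Box Z+c_j\geq0$, and $\Box Z+c_j\leq C/(1+u^2)$ if $q_j\geq3$.
\end{enumerate}
\end{lem}
\begin{proof}
The inequality holds at $t=0$ because $g_0\geq g_{N_j}$. The function $u$ is concave in directions orthogonal to its orbits. So $|\nabla u|$ does not decrease along downward gradient lines. These therefore reach the axis, and $|\nabla u|\leq1$.

Put $d=q_j-1$, $\omega=\log u$ and $\sigma=|\nabla\omega|$. Then $\Box\omega=-(d-1)u^{-2}$, and $\nabla^2\omega=\sigma^2g$ on the tangent spaces of the orbits. The Bochner and Kato inequalities give
\[
\Box\sigma\leq-d\sigma^3+2(d-1)u^{-2}\sigma,
\]
with equality on the model, where $\sigma=\varphi$. As $\Box\varphi=-(d-1)u^{-2}\dot\varphi-\ddot\varphi\sigma^2$, the model satisfies
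\begin{equation}\label{ode}
\ddot\varphi\varphi^2=d\varphi^3-(d-1)u^{-2}(2\varphi+\dot\varphi).
\end{equation}
Subtracting, on $\{\sigma>\varphi\}$ we find
\[
\Box(\sigma-\varphi)\leq\Gamma(\sigma-\varphi),\qquad\Gamma=-d(\sigma^2+\sigma\varphi+\varphi^2)+2(d-1)u^{-2}+\ddot\varphi(\sigma+\varphi).
\]
On this set $\varphi<\sigma\leq1/u$. As $u\to0$ we get $\sigma-\varphi=O(u)$ and $\Gamma=(-d+o(1))u^{-2}$. Away from $u=0$, $\ddot\varphi$ is bounded by \eqref{ode}, because $\varphi\asymp u^{-2}$ and $\dot\varphi=O(u^{-2})$ on the Bryant soliton. So $\Gamma$ is bounded above, while $(\sigma-\varphi)_+$ is bounded, continuous and zero on the axis. The maximum principle gives $\sigma\leq\varphi$.

Now (a) holds because $uu'$ is bounded on the model. For (b), compare the expansion $u=s-\lambda s^3/6+\cdots$ along a normal geodesic with that of the model. For (c), subtracting the model equation gives $\Box Z+c_j=\ddot Z(\varphi^2-\sigma^2)$. Here $\ddot Z\varphi^2=Z''-Z'\dot\varphi$ is positive and bounded, and is $O(u^{-2})$ on the Bryant soliton.
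\end{proof}

The next two lemmas bound the speed of the faces from below and from above. In (S), let $o$ be the fixed point of $H$.

\begin{lem}\label{lemfast}
In (C), $X_{\nu_i}(\cdot,t)\geq ct-C_i$ on $M$ for every $i$. In (S), $X_{\nu_j}(o,t)\geq c_jt-C\log(2+t)$.
\end{lem}
\begin{proof}
We may assume $t\geq1$. Fix the normal $\nu$, and take $v,\Lambda$ from (P3) with $\ep=1/t$. Solve
\[
y'(\tau)=\nabla X_{2\Lambda v-e}(y(\tau),t-\tau),\qquad 0\leq\tau\leq t .
\]
This defines a diffeomorphism $\Theta:y(0)\mapsto y(t)$. Let $J_\tau$ be the Jacobian of $y(0)\mapsto y(\tau)$ from $g(t)$ to $g(t-\tau)$. By (P2) and (P3),
\begin{align*}
\tfrac{d}{d\tau}\log J_\tau&=2\Lambda\Delta X_v-\Delta X_e+R\geq\Lambda\Delta X_v-C/t,\\
\big|\tfrac{d}{d\tau}X(y(\tau),t-\tau)-(2\Lambda v-e)\big|&\leq C\big(\Lambda\Delta X_v+1/t\big).
\end{align*}
Hence, for a suitable constant $C_0$, the function $\mathcal J=\log J_t+C_0$ is at least $1$ and satisfies
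\begin{equation}\label{char}
|X(\Theta y,0)-X(y,t)-t(2\Lambda v-e)|\leq C\mathcal J(y).
\end{equation}

Fix $x\in M$, with $x=o$ in (S), and put $z=X(x,t)+t(2\Lambda v-e)$. Let $B_m$ be the part of $B_{g(t)}(x,1)$ where $m\leq\mathcal J<m+1$. By \eqref{char}, $\Theta(B_m)$ lies in the preimage of $B(z,Cm)$ under $X(\cdot,0)$.

In (C) this preimage has $g_0$-volume at most $Cm^n$, whatever $z$ is. Indeed, it lies in the product of a ball in $e^\perp$ and an annulus in the cigar, both of width $O(m)$. In (S) we have $|z|\leq Ct$, and the volume is at most $C(t+m)^n$. Therefore $\vol_{g(t)}B_m$ is at most $Ce^{-m}m^n$ in (C), and at most $Ce^{-m}(t+m)^n$ in (S).

Unit balls have volume at least $C^{-1}$. So some $B_m$ is non-empty with $m\leq C$ in (C), and with $m\leq C\log(2+t)$ in (S). Thus $z$ lies within $Cm$ of $\Omega$. Pairing with $\nu$ and using $\nu\cdot v=0$ proves the lemma.
\end{proof}

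\begin{lem}\label{lemslow}
In (S), $|X(o,t)-te|\leq C\log(2+t)$. In (C), for each $t$ there is a point $x$ with $|X(x,t)-te|\leq C$.
\end{lem}
\begin{proof}
In (S), the function $\psi_j=Z_j+c_jt-X_{\nu_j}$ vanishes at $t=0$, has at most linear growth, and is a supersolution by Lemma \ref{lemgrad}(c). So $X_{\nu_j}(o,t)\leq c_jt$, and Lemma \ref{lemfast} gives the claim.

In (C), put $P=\sigma^2/\varphi^2\in[0,1]$. Then $\Box Z=-cP$ and $|\nabla Z|^2=P(1-e^{-cZ})$. Let $W=e^{-bZ}-\frac12e^{-2bZ}$. Since $c=5b$ and $e^{-cZ}\leq e^{-bZ}$,
\[
\Box W=Pb^2\Big((4+e^{-cZ})e^{-bZ}-(3+2e^{-cZ})e^{-2bZ}\Big)\leq4b^2PW\leq4b^2W .
\]
On the other hand, $\Phi=\sum_i\mu_ie^{-b(X_{\nu_i}-ct)}$ satisfies $\Box\Phi\geq(bc-b^2)\Phi=4b^2\Phi$. At $t=0$ we have $W\leq e^{-bZ}=\Phi$. So $W\leq\Phi$ for all $t$, which gives
\[
Z\geq\Psi(X-te)-b^{-1}\log2 .
\]
The $e^\perp$-component of $X(\cdot,0)$ identifies the axis with $e^\perp$, and $X(\cdot,t)-X(\cdot,0)$ is bounded. By Brouwer's theorem there is a point $x$ on the axis with $X(x,t)=se$ for some $s$. There $Z=0$, so $s\leq t+C$. Lemma \ref{lemfast} gives $s\geq t-C$.
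\end{proof}

\begin{lem}\label{lemcoarse}
For $t\geq1$ and $\ep>0$ the following hold, with constants independent of $t$.
\begin{enumerate}[(a)]
\item Every ball of radius $C_\ep$ contains a point $x'$ with $R\leq\ep$ on $B(x',1/\ep)$.
\item $|X(x)-X(y)|\geq(1-\ep)\,d(x,Hy)-C_\ep$ for all $x,y\in M$.
\item For every $x\in M$ and unit $v\in K$, there is a ray $\gamma$ from $x$ with $|(X\circ\gamma)'(s)-v|\leq C/s$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $R\leq C\Delta X_e$ and $|\nabla X_e|\leq1$. Integrating against a cutoff function shows that the mean of $R$ on any ball of radius $r$ is at most $C/r$. If (a) fails on a large ball, then the bound $|\nabla R|\leq C$ and Bishop--Gromov show that $R\geq\ep/2$ on a fraction of the doubled ball depending only on $\ep$. This bounds the radius and proves (a).

By \eqref{secondvar} and \eqref{Xbounds}, along a minimising geodesic of length $l$,
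\begin{equation}\label{straight}
|(X\circ\gamma)'(s_1)-(X\circ\gamma)'(s_2)|\leq C/s\qquad\text{for }s_1,s_2\in[s,l-s].
\end{equation}
For (b), take $\ep$ small, choose $x'$ near $x$ as in (a), and let $\gamma$ be a shortest geodesic from $x'$ to $Hy$. It is orthogonal to the orbits, and we may assume $l\geq2/\ep$. By Lemma \ref{lemgrad}(b), the point $\gamma(1/\ep)$ lies on a principal orbit. The normal space of this orbit has dimension $k$, so \eqref{Xbounds} gives $|(X\circ\gamma)'(1/\ep)|\geq1-C\ep$. Integrating \eqref{straight} and renaming $\ep$ gives (b).

For (c), fix $t$. Since $K\subset\Omega$, there are points $y_m$ with $X(y_m,t)-mv$ bounded as $m\to\infty$. By (b), shortest geodesics from $x$ to $Hy_m$ have length $(1+o(1))m$. So the mean velocity of their images tends to $v$. By \eqref{straight} they subconverge to the required ray.
\end{proof}

Let $K^*$ be the dual cone of $K$. The open set $\mathcal W=\inter K\cap\inter K^*$ is non-empty. Otherwise some $a\neq0$ would be non-negative on $K$ and non-positive on $K^*$, forcing $|a|^2\leq0$. For $w\in\mathcal W$ the function $X_w(\cdot,t)$ is proper and strictly convex. Its minimum $m_w(t)$ is attained at a unique point, which is fixed by $H$. By Lemmas \ref{lemfast} and \ref{lemslow}, $m_w(t)=(e\cdot w)t+O(\log(2+t))$.

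Theorem \ref{harnack} and Lemma \ref{lemmin} give $m_w''\geq-m_w'/(2t)\geq-C/t$. Comparing $m_w'(t)$ with its means over $[(1-\delta)t,t]$ and $[t,(1+\delta)t]$, and letting $\delta\to0$, we get
\begin{equation}\label{speed}
m_w'(t)\to e\cdot w\qquad\text{as }t\to\infty .
\end{equation}

Fix $w_0\in\mathcal W$, and let $o_t$ be the minimum point of $X_{w_0}(\cdot,t)$. For any $t_m\to\infty$, the flows $(M,g(t_m+t),o_{t_m})$ subconverge smoothly and equivariantly to an eternal flow $(M_\infty,g(t),o)$. The maps $X(\cdot,t_m+t)-X(o_{t_m},t_m)$ subconverge to a map that we again call $X$. In (S) we also allow $\alpha=\alpha_m$ to vary with $m$ and converge in $(0,L)$, with $L$ fixed. Lemmas \ref{lempres}, \ref{lemgrad} and \ref{lemcoarse} pass to the limit, apart from the strict inequality $\Ric>0$.

By Lemma \ref{lemgrad}(a), the orbits in $M_\infty$ at distance $r$ from $o$ have diameter $O(1+\sqrt r)$. So by Lemma \ref{lemcoarse}(b), $X/r$ is a Gromov--Hausdorff approximation from $(M_\infty,r^{-2}g)$ to its image as $r\to\infty$. Any subsequential limit $K'\subset\R^k$ of the images is isometric to the asymptotic cone, and is therefore a convex cone. By Lemma \ref{lemcoarse}(c), $K'\supset K$.

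\begin{prop}\label{propsoliton}
The limit $(M_\infty,g(0))$ is a steady gradient Ricci soliton with $\Ric>0$ and $R+|\nabla f|^2=1$. It is equivariantly diffeomorphic to $\R^n$ with a linear action, and $f-X_e=o(r)$ at infinity. In (C), $K'=K$.
\end{prop}
\begin{proof}
Consider first (C). The set $\{x:\nu_i\cdot x\geq-C_i\text{ for all }i,\ w_0\cdot x\leq C\}$ is closed and convex with trivial recession cone, so it is compact. By Lemmas \ref{lemfast} and \ref{lemslow}, $X(o_t,t)-te$ is therefore bounded. Hence each $X_{\nu_i}$ is bounded below on every time slice of the limit. So $K'=K$, no time slice contains a line, and $X_{w_0}$ is proper. Its large sublevel sets are diffeomorphic to sublevel sets in $M$, which are balls. Thus $M_\infty$ is simply connected, and the strong maximum principle gives $\Ric>0$.

In (S), Lemma \ref{lemgrad}(b) gives $\Ric>0$ at $o$ at all times, and hence everywhere. In both settings $X_{w_0}(\cdot,0)$ is now strictly convex with a critical point, and its gradient flow gives the diffeomorphism.

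For $w$ near $w_0$ and $t$ near $0$, the function $X_w(\cdot,t)$ has a non-degenerate minimum point. This point is a limit of minimum points in $M$, so \eqref{speed} gives $\Delta X_w=e\cdot w$ there. By Lemma \ref{lemmin}, the quantity $\mathcal Z$ of $h=\nabla^2X_w$ vanishes there. On the limit, Theorem \ref{harnack} gives $\mathcal Z\geq0$ and $\Box\mathcal Z\geq0$. By the strong maximum principle $\mathcal Z=0$ for $t\leq0$, and \eqref{harnackevol} gives $\nabla V=\Ric$. So $V=\nabla f$ with $\nabla^2f=\Ric$. As $\Ric>0$ there are no non-zero parallel fields, so $V$ does not depend on $w$.

The identity $\dv h+h(V)=0$ says that $\Delta X_w+\langle\nabla f,\nabla X_w\rangle$ is constant. Evaluating it at the minimum point, and varying $w$, we get
\[
\Delta X+dX(\nabla f)=e .
\]
By \eqref{Xbounds}, $|dX(\nabla f-\nabla X_e)|\leq CR$. Invariant vector fields are orthogonal to the orbits. So $|\nabla f-\nabla X_e|\leq CR$ and $|\nabla X_e|=1+O(R)$ wherever $R$ is small. Since $\inf R=0$, this gives $R+|\nabla f|^2=1$.

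Finally, $f-X_e$ is Lipschitz and its Hessian is $O(\Ric)$. Take $x'$ as in Lemma \ref{lemcoarse}(a). Along any minimising geodesic from $x'$, \eqref{secondvar} shows that $f-X_e$ has slope $O(\ep)$ except within $1/\ep$ of the ends. Hence $f-X_e=o(r)$.
\end{proof}

\section{Geometry at infinity}\label{s5}

\subsection{The cone of the limit}
In (S) we must still show that $K'=K$. Sphere fibres and circle fibres require different arguments.

\begin{lem}\label{lemsphere}
In (S), if $q_j\geq3$, then $|Z_j-X_{\nu_j}|\leq C\log(2+d(o,\cdot))$ on $(M_\infty,g(0))$.
\end{lem}
\begin{proof}
On the original flow, $\psi=Z_j+c_jt-X_{\nu_j}$ has zero initial data and satisfies $0\leq\Box\psi\leq C/(1+u^2)$. For an interval $I=[s_0,s_1]$, let $\psi_I$ solve $\Box\psi_I=\mathbf 1_I\Box\psi$ with zero initial data. Let $d=q_j-1$. From $\Box u^2=-2(d-1)-4|\nabla u|^2$ and $|\nabla u|\leq1$ we obtain, for $t\geq s_0$,
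\[
\Box\Big[\log\big(1+u^2+2(d+1)(t-s_0)\big)-\log(1+u^2)\Big]\geq\frac{2(d-1)}{1+u^2}.
\]
Hence $0\leq\psi_I\leq C\log(2+|I|)$ at all times. For $t>s_1$ the function $2(t-s_1)|\nabla\psi_I|^2+\psi_I^2$ is a subsolution, so $|\nabla\psi_I|\leq C(t-s_1)^{-1/2}\log(2+|I|)$.

Fix $x,y,t$ and put $D=2+d_{g(t)}(x,y)^2$. Cover $[0,t]$ by $[t-D,t]$ and the intervals $[t-2^{m+1}D,t-2^mD]$, $m\geq0$, intersecting each with $[0,t]$. Use the bound on $\psi_I$ for the first interval and the gradient bound for the others. Summing gives $|\psi(x,t)-\psi(y,t)|\leq C\log D$, and this passes to the limit.
\end{proof}

Let $\gamma_j:[0,\infty)\to M_\infty$ be a unit speed geodesic from $o$ in the $j$-th axis. By symmetry $\nabla f$ is tangent to $\gamma_j$. So $R=1-((f\circ\gamma_j)')^2$ decreases along $\gamma_j$ to a limit $R_j\in[c_j^2,1)$.

\begin{lem}\label{lemcircle}
In (S), if $q_j=2$, then $R_j=c_j^2$.
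\end{lem}
\begin{proof}
Put $Q=1-c_j^2u_j^2/4\geq0$. We claim that $Q\leq CR$ along the original flow. This holds at $t=0$ by \eqref{traces}. If $\vartheta$ is a unit vector along the circle orbit, then $dX(\nabla u_j)=u_j\nabla^2X(\vartheta,\vartheta)$. As $u_j$ is bounded, \eqref{Xbounds} gives $|\nabla u_j|\leq CR$ where $R$ is small. The same bound holds elsewhere because $|\nabla u_j|\leq1$. Hence $\Box Q=c_j^2|\nabla u_j|^2\leq C\,\Box R$, and the claim follows.

Since $\Ric(\gamma_j',\gamma_j')=(f\circ\gamma_j)''$ is integrable, it tends to zero along some sequence $s_m\to\infty$. In the other directions tangent to the axis, $\Ric$ equals $(f\circ\gamma_j)'(\log u_i\circ\gamma_j)'$ with $i\neq j$. This is at most $1/s$ by the concavity of $u_i$. So a pointed limit based at $\gamma_j(s_m)$ is a non-flat steady soliton whose Ricci tensor has an $(n-2)$-dimensional kernel. Its universal cover is the product of $\R^{n-2}$ and a cigar.

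The Killing field of $O(q_j)$ converges to a Killing field that vanishes at the base point, and whose derivative there is the unit rotation of the plane tangent to the cigar. So the base point is the tip, where $R=R_j$, and $u_j^2\to4/R_j$ at infinity in the cigar. There $R\to0$, so $0\leq Q\leq CR$ forces $R_j=c_j^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and of existence in Theorem \ref{thmC}]
We first identify $K'$ in (S). The functions $X_v\circ\gamma_j$, $v\in K$, are convex and Lipschitz. So $(X\circ\gamma_j)'$ converges to a vector $v_j$ with $|v_j|\leq1$. By Proposition \ref{propsoliton}, $e\cdot v_j=\sqrt{1-R_j}>0$. If $q_j\geq3$, then $\nu_j\cdot v_j=0$ by Lemma \ref{lemsphere}. If $q_j=2$, then $e\cdot v_j=\sqrt{1-c_j^2}$ by Lemma \ref{lemcircle}. In either case the angle between $e$ and $v_j$ is at most $\arcsin c_j$.

The orbit space $M_\infty/H$ is a non-negatively curved quadrant bounded by $\gamma_1$ and $\gamma_2$. Its rescalings converge to $K'$ without collapsing. By Perelman's stability theorem \cite{Kap}, their boundaries converge to $\partial K'$. So $K'$ is bounded by the rays through $v_1$ and $v_2$, and its angle is at most $\alpha+\beta$. Since $K'\supset K$, we get $K'=K$, and both angle bounds are equalities. The first axis is $\Sigma_q$ and the second is $\Sigma_p$. This proves (i) and (ii), and (iii) is Lemma \ref{lemgrad}(b).

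Next we show that $\Rm>0$ in both settings. Suppose $M_\infty$ is a Riemannian product. Both factors are then non-compact, non-flat steady solitons. In (S) this is impossible, since an acute sector is not a product of non-trivial cones. In (C) the asymptotic cone would have dimension at most $n-2$, which is also impossible.

So $M_\infty$ is irreducible. It is not Einstein, because it is non-compact with $\Ric>0$. By Berger's theorem its holonomy is $SO(n)$ or $U(n/2)$. In the second case every isometry preserves the K\"ahler form up to sign. But $H$ contains an element acting on $T_oM_\infty$ as a hyperplane reflection, and this rules out the second case, as $n\geq3$. Thus $\Rm$ has full rank.

It remains to prove (iv). Let $p,q\geq3$ and $|\Rm|\leq r^{-2}$ on $B(x,r)$. By the injectivity radius bound we may assume that $r$ is large. Then the ball consists of principal points. By Lemma \ref{lemgrad}, the sectional curvature of planes tangent to the $j$-th sphere is
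\[
(1-|\nabla u_j|^2)u_j^{-2}\geq C^{-1}(1+u_j^2)^{-1}.
\]
So $u_j\geq r/C$ on the ball. As $u_j$ is $1$-Lipschitz, also $u_j\geq u_j(x)/C$ there. By \eqref{Xbounds}, $X$ is locally $2$-bi-Lipschitz on the corresponding part of the orbit space. Lifting segments shows that the ball of radius $r/4$ about $Hx$ in the orbit space has area at least $r^2/C$. The product of this ball with spherical balls of angular radii $r/(4u_j(x))$ lies in $B(x,r)$, and has volume at least $r^n/C$.
\end{proof}

\begin{rmk}\label{rmkrange}
Suppose an $O(p)\times O(q)$ symmetric metric with $\sec>0$ is asymptotic to a sector of angle $L$. Then $SO(p)\times SO(q)$ acts trivially on the sector, which is therefore also the asymptotic cone of the orbit space. The orbit space is a quarter of a totally geodesic, positively curved plane. By Gauss--Bonnet, $L<\pi/2$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thmB}]
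Fix $L$. Let $\varrho(\alpha,t)$ be the ratio of $p(p-1)\lambda_p$ to $q(q-1)\lambda_q$ at $(o,t)$ in the flow with parameters $(\alpha,L-\alpha)$. By compactness and uniqueness of Ricci flows, $\varrho$ is continuous in $\alpha$. In any limit soliton, Lemma \ref{lemgrad}(b) gives $p(p-1)\lambda_p\geq\sin^2\alpha$ and $q(q-1)\lambda_q\geq\sin^2(L-\alpha)$. The sum of these two quantities is at most $R(o)=1$. Hence
\[
\tan^2\alpha\leq\liminf_{t\to\infty}\varrho(\alpha,t)\leq\limsup_{t\to\infty}\varrho(\alpha,t)\leq\cot^2(L-\alpha).
\]
Put $\varrho_0=\theta\,p(p-1)/(q(q-1))$. By hypothesis there are $0<\alpha_0<\alpha_1<L$ with $\cot^2(L-\alpha_0)<\varrho_0<\tan^2\alpha_1$. So for each large integer $m$ there is $\alpha_m\in[\alpha_0,\alpha_1]$ with $\varrho(\alpha_m,m)=\varrho_0$. A subsequential limit of these flows at the times $t_m=m$ is the required soliton.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
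Let $k=n-1\geq3$. Fix $c\in(0,1)$ and orthonormal vectors $e,a\in\R^k$. The sphere $\{|\nu|=1,\ \nu\cdot e=c\}$ has dimension $k-2\geq1$. So its open half $\{\nu\cdot a>0\}$ contains $k$ linearly independent vectors. They define a circumscribed cone $K$ without lines, and $a\in K$. In the corresponding soliton, the blow-down of $f$ vanishes at $a$. A strictly convex function with a critical point grows at least linearly, so $f$ has no critical point. Since $\nabla R=-2\Ric(\nabla f)$ and $\Ric>0$, neither does $R$.
\end{proof}

\subsection{The necessary condition}
From now on $(M^n,g,f)$ is any steady gradient Ricci soliton with $\Rm>0$, and $k=n-1$. Then $M\cong\R^n$. The curvature and its derivatives are bounded, and the injectivity radius is bounded below.

\begin{lem}\label{lemGB}
Suppose $\rho_i\to\infty$ and $(M,\rho_i^{-2}g,z_i)$ converges to the half-space $(\{x_k\geq0\}\subset\R^k,0)$. Suppose also that $\rho_i^{-k}\vol_g\to U_0\,dx$ for a constant $U_0\geq0$, and that $(f-f(z_i))/\rho_i\to e\cdot x$ for some $e=(e_1,\dots,e_k)$. Then $U_0e_k=4\pi$.
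\end{lem}
\begin{proof}
We omit the index $i$. For $j\leq k$, choose $p_j\in M$ corresponding to a point of the positive $x_j$-axis that tends to infinity sufficiently slowly. Let
\[
b_j=\mathrm{const}-\sqrt{d(p_j,\cdot)^2+\rho^2},\qquad b_j(z)=0 .
\]
Then $b_j/\rho\to x_j$, $|\nabla b_j|\leq1$ and $\Delta b_j\geq-n/\rho$. The smooth functions $Y_j=e^{\Delta}b_j$ have the same three properties.

Consider points of $B(z,D\rho)$ for a fixed $D$, and assume $Y_k\geq\rho/D$ whenever $Y_k$ is involved. By Toponogov's theorem, segments from such a point to points in the directions $\pm x_j$, at distance comparable to $\rho$, are almost opposite for equal $j$ and almost orthogonal for different $j$. Take a smooth limit of the unscaled manifolds based at such points. Then $b_j$ and its analogue for the direction $-x_j$ converge, up to constants, to convex functions with constant sum. So the limits of the $b_j$ are affine with orthonormal gradients, and they are fixed by the heat semigroup. Therefore, uniformly at these points,
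\begin{equation}\label{split}
\langle\nabla Y_j,\nabla Y_l\rangle\to\delta_{jl},\qquad\nabla^2Y_j\to0,\qquad\langle\nabla f,\nabla Y_j\rangle\to e_j .
\end{equation}
The last limit follows from the convexity of $f$ along the segments in the directions $\pm x_j$.

Since $\Delta Y_j\geq-n/\rho$, we have $\int_{B(z,D\rho)}|\Delta Y_j|=O(\rho^{k-1})$. Integrate Bochner's formula against a cutoff function and use \eqref{split}. For $j<k$ this gives
\begin{equation}\label{bochner}
\int_{B(z,10\rho)}\big(|\nabla^2Y_j|^2+\Ric(\nabla Y_j,\nabla Y_j)\big)=o(\rho^{k-1}).
\end{equation}

Write $Y'=(Y_1,\dots,Y_{k-1})$. For $|y|<2$ and $\tau\in(\frac12,3)$, let $F_{y,\tau}$ be the set of points in $B(z,10\rho)$ with $Y'=\rho y$ and $Y_k\leq\rho\tau$. By \eqref{split} and Ehresmann's theorem, these are mutually diffeomorphic compact orientable surfaces, and their boundaries are the fibres of a trivial bundle. Two points of $\partial F_{y,\tau}$ are at distance $o(\rho)$, so they can be joined within this bundle. Hence $\partial F_{y,\tau}$ is a single circle. Any point of $F_{y,\tau}$ can be joined to $\{Y_k=\rho\tau\}$ by a segment on which $Y'$ changes by $o(\rho)$. So $F_{y,\tau}$ has no closed component. Its Euler characteristic $\chi$ is therefore odd and at most $1$.

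Let $\xi\geq0$ be smooth and supported in the unit ball of $\R^{k-1}$, with integral $1$. Let $\eta$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\zeta=\xi(Y'/\rho)\eta(Y_k/\rho)$ on $B(z,10\rho)$, and extend it by zero. Since $R=\Delta f$, \eqref{split} gives
\begin{equation}\label{flux}
\rho^{1-k}\int\zeta R=-\rho^{1-k}\int\langle\nabla f,\nabla\zeta\rangle\longrightarrow-U_0\int_{\{x_k\geq0\}}\partial_e(\xi\eta)\,dx=U_0e_k .
\end{equation}

Now average the Gauss--Bonnet formula for $F_{y,\tau}$ with weight $-\xi(y)\eta'(\tau)$, using the coarea formula. By the Gauss equation and $\sec\geq0$, twice the Gauss curvature of $F_{y,\tau}$ differs from $R$ by at most a constant times the sum of the integrands in \eqref{bochner}. By \eqref{split}, the Jacobians tend to $1$ and the geodesic curvature of the boundary tends to $0$, both uniformly. Hence $\rho^{1-k}\int\zeta R=4\pi\chi+o(1)$. The left side is non-negative, so eventually $\chi=1$. Comparing with \eqref{flux} finishes the proof.
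\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thmC}]
Suppose the asymptotic cone is $K\subset\R^k$, and fix $x_0\in M$. A line in $K$ would give a line in $M$, contradicting $\Rm>0$. So $K$ contains no line.

We claim that $\vol B(x_0,r)=O(r^k)$. Otherwise there are $r_i\to\infty$ with $r_i^{-k}\vol B(x_0,r_i)\to\infty$. Let $\phi_t$ be the flow of $\nabla f$, fix $\ep\in(0,1)$, and put $B_i=B(x_0,\ep r_i)$. By Petrunin's bound and Bishop--Gromov, for $|t|\leq r_i$,
\[
\frac d{dt}\vol\phi_t(B_i)\leq\int_{B(x_0,2r_i)}R\leq Cr_i^{k-1}=o(\vol B_i/r_i).
\]
The Jacobian of $\phi_t$ is $\exp\int_0^tR\circ\phi_s\,ds$. So there are $y_i\in B_i$ with $\int_{-r_i}^{r_i}R(\phi_ty_i)\,dt\to0$. As $|\nabla f|^2=1-R$, we get $f(\phi_{r_i}y_i)-f(\phi_{-r_i}y_i)=2r_i-o(1)$. Thus $K$ contains a segment of length $2$ whose midpoint is within $\ep$ of $0$. Letting $\ep\to0$ produces a line in $K$. This contradiction proves the claim.

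Along some sequence $r_i\to\infty$, the functions $(f-f(x_0))/r_i$ and the measures $r_i^{-k}\vol_g$ now converge on $K$. By \eqref{secondvar} the limit function is affine on segments, so it equals $e\cdot x$ for some $e\in\R^k$. The Brunn--Minkowski inequality with exponent $1/n$ holds on $M$ \cite{CMS}, and passes to the limit measure. By Borell's theorem \cite{Bor}, a measure on $\R^k$ with this property is $U\,dx$ with $U^{1/(n-k)}$ concave on its support. Here $n-k=1$, so $U\geq0$ is concave on $\inter K$. Extend $U$ to $\partial K$ by its limits along segments from the interior. Then $U$ is concave and non-negative on $K$, so
\begin{equation}\label{mono}
U(x+y)\geq U(x)\qquad\text{for }x,y\in K .
\end{equation}

Let $z\in\partial K$ be a point with a unique inner unit normal $\nu(z)$. Blowing up $K$ at $z$ gives a half-space with constant density $U(z)$. A diagonal argument and Lemma \ref{lemGB} yield
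\[
U(z)\,\nu(z)\cdot e=4\pi .
\]
In particular $U(sz)=U(z)$ for all $s>0$. If $x\in\inter K$, then $x-sz\in K$ for small $s$, so \eqref{mono} gives $U(x)\geq U(z)$. Letting $x$ tend to another such boundary point $z'$, we get $U(z')\geq U(z)$. By symmetry, $U$ takes one value at all these points. Hence $\nu(z)\cdot e$ is a positive constant.

The cone $K$ is the intersection of the half-spaces $\{\nu(z)\cdot x\geq0\}$. After normalising $e$ to unit length, the constant is less than $1$ because $K$ is not a half-space. So $K$ is circumscribed.
\end{proof}

\end{document}
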